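\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\KG}{\mathcal K_G}
\newcommand{\KT}{\mathcal K_{\rm tp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\overline B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\curl}{curl}

\title{\large\bf Characterizing $W^{2,p}$ submanifolds by global curvatures:\\ the critical exponent and the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

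\begin{document}
\maketitle

\begin{abstract}
Kolasi\'nski, Strzelecki and von der Mosel proved that for $p>m$ an $m$-fine set in $\R^n$ is a $W^{2,p}$ submanifold exactly when its global Menger curvature, or its global tangent-point curvature, is in $L^p$. We extend this to the scale invariant exponent $p=m\ge2$, in every codimension, with bi-Lipschitz $W^{2,m}$ charts in place of graphs. The resulting range $p\ge m$, $p>1$ is optimal. The theorem also holds for all compact topological manifolds, with no assumption on measure or flatness, and it has a version for sets with holes. We show that the conjecture of those authors on $W^{2,m}$ graphs is false in codimension one and true in every higher codimension. As further consequences, graphs of scalar $W^{2,m}$ functions on $\R^m$ have bi-Lipschitz charts for all $m$, and a question of David and Vellis on critical integral Menger curvature has a positive answer. The main tool is a theorem of Bourgain and Brezis, which we use to correct a parametrization at each step of a Reifenberg type construction.
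\end{abstract}

\section{Introduction}

For which $p$ can one recognize the $m$-dimensional $W^{2,p}$ submanifolds among compact subsets of $\R^n$ by integrating a curvature that is defined without derivatives? Kolasi\'nski, Strzelecki and von der Mosel \cite[Theorem 1.4]{KSM} showed that this is possible for $p>m$, provided that the set has enough measure in each ball and no large holes where it is flat. They left the scale invariant case $p=m$ open, and conjectured that for $p=m>1$ a $W^{2,p}$ submanifold can have infinite energy. We determine the exact range of exponents, decide the conjecture, and show what happens without the two a priori assumptions.

Throughout, $0<m<n$, the set $\Sigma\subset\R^n$ is compact with more than one point, and $\mu$ is the restriction of $\Ha^m$ to $\Sigma$. Open and closed balls are written $B(x,r)$ and $\cB(x,r)$. For $H$ in the Grassmannian $G(n,m)$, the orthogonal projections onto $H$ and $H^\perp$ are $P_H$ and $Q_H$. Manifolds have no boundary.

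\subsection{Statement of results}

For $x\in\Sigma$ and $r>0$ put
\begin{align*}
\beta(x,r)&=\frac1r\inf_{H\in G(n,m)}\ \sup_{z\in\Sigma\cap\cB(x,r)}\dist(z,x+H),\\
\theta(x,r)&=\frac1r\inf_{H\in G(n,m)}d_{\Ha}\bigl(\Sigma\cap\cB(x,r),(x+H)\cap\cB(x,r)\bigr),
\end{align*}
where $d_\Ha$ is the sum of the two one-sided Hausdorff distances. The next two definitions come from \cite{KSM}. (There $\beta$ is defined with open balls; our convention can only enlarge the class of fine sets.)

\begin{definition}[\textbf{fine sets}]\label{def:fine}
$\Sigma$ is \emph{$m$-fine} if there are $A_\Sigma,M_\Sigma>0$ such that, for $x\in\Sigma$ and $0<r\le\diam\Sigma$,
\[
\text{(i)}\quad \mu(B(x,r))\ge A_\Sigma r^m,\qquad\qquad
\text{(ii)}\quad \theta(x,r)\le M_\Sigma\,\beta(x,r).
\]
\end{definition}

\begin{definition}[\textbf{global curvatures}]
Let
\[
K(x_0,\dots,x_{m+1})=\frac{\Ha^{m+1}(\conv\{x_0,\dots,x_{m+1}\})}{(\diam\{x_0,\dots,x_{m+1}\})^{m+2}},
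\]
with $K=0$ if all the points coincide. The \emph{global Menger curvature} and the \emph{global tangent-point curvature} at $x\in\Sigma$ are
\[
\KG(x)=\sup_{x_1,\dots,x_{m+1}\in\Sigma}K(x,x_1,\dots,x_{m+1}),\qquad
\KT(x,H)=\sup_{y\in\Sigma\setminus\{x\}}\frac{2|Q_H(y-x)|}{|y-x|^2}.
\]
\end{definition}

\begin{definition}[\textbf{Sobolev submanifolds}]\label{def:mfd}
A set $M\subset\R^n$ is a \emph{$W^{2,p}$ submanifold} if it is covered by relatively open sets $\Phi(U)$, where $U\subset\R^m$ is open and $\Phi\in W^{2,p}(U,\R^n)$ is bi-Lipschitz. We call $M$ \emph{$W^{2,p}$-graphical} if near each of its points it coincides with the graph of a continuous $W^{2,p}$ map over some $m$-plane.
\end{definition}

The second notion is the one used in \cite{KSM}. For $p>m$ the two agree, by the Sobolev embedding and the inverse function theorem. For $p=m$ they differ, and Theorem~\ref{thm:graph} shows that only the first one can appear in our main result.

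\begin{theorem}\label{thm:main}
Let $m\le p<\infty$ and $p>1$. Assume that $\Sigma$ is $m$-fine, or that $\Sigma$ is a topological $m$-manifold. Then the following are equivalent:
\begin{enumerate}
\item[\rm(1)] $\Sigma$ is a $W^{2,p}$ submanifold;
\item[\rm(2)] $\KG\in L^p(\mu)$;
\item[\rm(3)] $\KT(\cdot,H(\cdot))\in L^p(\mu)$ for some map $H\colon\Sigma\to G(n,m)$.
\end{enumerate}
\end{theorem}

If the local energy has size $\eps$, our charts have distortion $1+O(\eps^2)$, and this order is optimal; see Theorem~\ref{thm:local}. Condition (ii) serves only to exclude proper subsets of submanifolds.

\begin{theorem}[\textbf{sets with holes}]\label{thm:holes}
Let $m\le p<\infty$ and $p>1$, and assume only condition {\rm(i)} of Definition~\ref{def:fine}. Then each of {\rm(2)} and {\rm(3)} is equivalent to
\begin{enumerate}
\item[\rm(1$'$)] each point of $\Sigma$ has a neighbourhood in $\Sigma$ that is contained in a $W^{2,p}$ submanifold.
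\end{enumerate}
\end{theorem}

By the next result, Theorem~\ref{thm:main} fails for every other $p\in[1,\infty)$, in both classes of sets.

\begin{theorem}[\textbf{the range of exponents}]\label{thm:range}
Let $1\le p<\infty$.
\begin{enumerate}
\item[\rm(a)] If $p>\max(1,m/2)$, then {\rm(1)} implies {\rm(2)} and {\rm(3)}. If moreover $\Sigma$ is locally a Lipschitz graph, the three conditions are equivalent.
\item[\rm(b)] If $p\le\max(1,m/2)$, some compact submanifold of class $C^1\cap W^{2,p}$ satisfies neither {\rm(2)} nor {\rm(3)}.
\item[\rm(c)] If $p<m$, there are an $m$-fine set and a topological $m$-sphere that satisfy {\rm(2)} and {\rm(3)} but not {\rm(1)}.
\end{enumerate}
\end{theorem}

In particular, the conjecture of \cite{KSM} is false for Lipschitz graphs. For general graphs the answer depends on the codimension.

\begin{theorem}[\textbf{graphs at the critical exponent}]\label{thm:graph}
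Let $p=m\ge2$.
\begin{enumerate}
\item[\rm(a)] If $n=m+1$, every compact $W^{2,m}$-graphical set satisfies {\rm(1)}, {\rm(2)} and {\rm(3)}. In particular, the graph of any $f\in W^{2,m}_{\rm loc}(\R^m,\R)$ has local bi-Lipschitz parametrizations.
\item[\rm(b)] If $n\ge m+2$, some $m$-fine $W^{2,m}$-graphical set satisfies neither {\rm(2)} nor {\rm(3)}.
\item[\rm(c)] For every $n>m$, some compact $W^{2,m}$ submanifold has a point near which it is not a graph over any $m$-plane.
\end{enumerate}
\end{theorem}

\begin{remark}
For $m=2$, the last assertion of (a) is a theorem of Toro \cite{T1}; see also M\"uller and \v Sver\'ak \cite{MS}, and Bi and Zhou \cite{BZ} for varifolds. In higher dimensions, the criteria of Toro \cite{T2} and of David and Toro \cite{DT} require square summable flatness at each point, which can fail on a $W^{2,m}$ submanifold if $m\ge3$ (Section~\ref{sec:graphs}). Martino and Rivi\`ere \cite{MR} construct harmonic coordinates under a bound on the second fundamental form that is stronger than an $L^m$ bound. On the other hand, a normal with small, or even vanishing, mean oscillation does not yield bi-Lipschitz control, by recent examples of Huang and Bian \cite{HB} and of Huang, Bian and Li \cite{HBL}.
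\end{remark}

\begin{remark}
For curves and the classical global curvature, the characterization goes back to Strzelecki and von der Mosel \cite{SM1}, who also showed that it fails for $p=1$. The linear models of Theorem~\ref{thm:range}(a) and Theorem~\ref{thm:holes} are Calder\'on's description of Sobolev spaces by maximal functions \cite{Ca} and Shvartsman's description of their traces on regular sets \cite{Sh}.
\end{remark}

If one asks for bi-Lipschitz charts only, the method needs much less. Let $X_i$ be a maximal $2^{-i}$-separated subset of $\Sigma$.

\begin{theorem}[\textbf{summable flatness}]\label{thm:sum}
Suppose that $\sum_{i\ge0}\sum_{x\in X_i}\theta(x,100\cdot2^{-i})^q<\infty$ for some $q\in[1,\infty)$. Then, for every $L>1$, each point of $\Sigma$ has a neighbourhood in $\Sigma$ that is $L$-bi-Lipschitz homeomorphic to an open subset of $\R^m$.
\end{theorem}

This applies to the energies
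\[
\mathcal E^l_p(\Sigma)=\int_{\Sigma^l}\ \sup_{x_l,\dots,x_{m+1}\in\Sigma}K(x_0,\dots,x_{m+1})^p\,d\mu(x_0)\cdots d\mu(x_{l-1}),\qquad 1\le l\le m+2.
\]
For $p>ml$ they force $C^{1,\alpha}$ regularity. This was shown by Kolasi\'nski \cite{Ko} for fine sets, and by David and Vellis \cite{DV} for linearly locally contractible (LLC) manifolds, those in which every small ball of radius $r$ contracts inside the concentric ball of radius $Cr$. David and Vellis ask whether a compact LLC manifold with $\mathcal E^{m+2}_{m(m+2)}<\infty$ has quasisymmetric, or even bi-Lipschitz, charts.

\begin{corollary}\label{cor:DV}
Let $\Sigma$ be $m$-fine or an LLC $m$-manifold. If $\mathcal E^l_{ml}(\Sigma)<\infty$ for some $2\le l\le m+2$, then the conclusion of Theorem~\ref{thm:sum} holds.
\end{corollary}

\subsection{Main ideas and plan of the proof}

The difficult implication is (2)$\Rightarrow$(1). For $p=m$ the beta numbers decay at no definite rate and tangent planes may rotate without limit, so the route through $C^{1,\alpha}$ graphs taken in \cite{KSM} is closed.

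In the manner of Reifenberg \cite{Re} and of David and Toro \cite{DT}, we build smooth surfaces $M_k$ that approximate $\Sigma$ at scale $2^{-k}$. Their second fundamental forms stay small in $L^m$, but the natural parametrization may gain distortion at every step. We therefore change parameters after each step. An orthonormal coframe of $M_k$ has exterior derivative small in $L^m$. By a theorem of Bourgain and Brezis \cite{BB}, it differs from an exact coframe by a form that is small in $W^{1,m}$ \emph{and in} $L^\infty$. Integrating the exact coframe resets the distortion to $1+O(\eps^2)$.

Constructing coordinates from frames is an established idea; see H\'elein \cite{He} and Heinonen and Keith \cite{HK}. Huang and Bian \cite{HB} transport frames across scales, with quadratic errors, and embed $N$ points of a chord-arc hypersurface with constant $\gamma$ with distortion $1+O(\gamma^2\log N)$. What we add is the Bourgain--Brezis correction. For topological manifolds we use linking, as in \cite{SM2}, except that the linked spheres are found by slicing and are not assumed to exist.

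Section 2 contains the analytic tools. Section 3 constructs the charts, and Section 4 proves the converse implications. The examples are in Section 5, and Section 6 proves Theorem~\ref{thm:sum} and Corollary~\ref{cor:DV}.

\section{Preliminaries}

We identify $H\in G(n,m)$ with the matrix $P_H$, and use the identity $\|P_H-P_{H'}\|=\|Q_HP_{H'}\|$ for planes of equal dimension. The mean of $g$ over a ball $B$ is $g_B$, and $\mathsf M$ is the Hardy--Littlewood maximal operator. If $D\Psi$ is injective, $P_\Psi$ denotes the projection onto its image.

\subsection{Simplices and beta numbers}

\begin{lemma}\label{lem:simplex}
Let $x\in\Sigma$.
\begin{enumerate}
\item[\rm(a)] $\KG(x)\le\KT(x,H)$ for every $H\in G(n,m)$.
\item[\rm(b)] $\beta(x,r)^{m+1}\le C(m)\,r\,\KG(x)$ for every $r>0$.
\item[\rm(c)] If $\KG\in L^p(\mu)$ for some $p<\infty$, then $\mu(\Sigma)<\infty$.
\end{enumerate}
\end{lemma}

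\begin{proof}
(a) Let $v_i=x_i-x$ be the edges of a simplex of diameter $d$. Then $|Q_Hv_i|\le\frac12\KT(x,H)d^2$ and $P_Hv_1\wedge\dots\wedge P_Hv_{m+1}=0$. Replacing one factor at a time gives $|v_1\wedge\dots\wedge v_{m+1}|\le\frac{m+1}2\KT(x,H)d^{m+2}$. Divide by $(m+1)!$.

(b) Put $x_0=x$. By the definition of $\beta$ we can successively choose $x_1,\dots,x_{m+1}\in\Sigma\cap\cB(x,r)$ with
\begin{equation}\label{eq:greedy}
\dist(x_i,\aff\{x_0,\dots,x_{i-1}\})\ge\beta(x,r)\,r .
\end{equation}
The resulting simplex has volume at least $(\beta(x,r) r)^{m+1}/(m+1)!$ and diameter at most $2r$.

(c) This is clear if $\Sigma$ lies in an affine $m$-plane. Otherwise $\inf_x\beta(x,\diam\Sigma)>0$ by compactness, so $\inf\KG>0$ by (b).
\end{proof}

Since $\KG$ is lower semicontinuous, hence measurable, (a) shows that (3) always implies (2).

\subsection{Maps with small second derivatives}

Let $B=B(\xi,r)\subset\R^N$, $s\ge1$ and $s>N/2$. The Poincar\'e inequality and the embedding $W^{2,s}(B)\subset C^0(\cB)$ give
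\begin{equation}\label{eq:affine}
\sup_{\zeta\in\cB}|F(\zeta)-F(\xi)-(DF)_B(\zeta-\xi)|\le Cr^{2-N/s}\|D^2F\|_{L^s(B)} .
\end{equation}

\begin{lemma}\label{lem:bilip}
Let $\xi\ne\zeta$ be points of $\R^m$ and $B=B(\frac{\xi+\zeta}2,|\xi-\zeta|)$. If $F\in W^{2,m}(B,\R^n)$ is Lipschitz and almost everywhere satisfies $|DF\,v|\ge a|v|$ for all $v$, then
\[
|F(\xi)-F(\zeta)|^2\ge\bigl(a^2-C\|D^2F\|_{L^m(B)}^2\bigr)|\xi-\zeta|^2 .
\]
\end{lemma}

\begin{proof}
After a similarity, $\xi=0$ and $\zeta=(1,0,\dots,0)$. Put $\eta=\|D^2F\|_{L^m(B)}$ and $g=\partial_1F-(\partial_1F)_B$. If $m=1$, then $|g|\le\eta$. If $m\ge2$, apply Morrey's inequality on the $(m-1)$-dimensional slices of the cylinder $(0,1)\times\{|w|<\frac12\}\subset B$, and then Poincar\'e's inequality on $B$. This gives $\int_0^1\|g(t,\cdot)\|_\infty^m\,dt\le C\eta^m$. In both cases the variance of $t\mapsto\partial_1F(t,w)$ is at most $C\eta^2$ for almost every $w$. Hence
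\[
|F(1,w)-F(0,w)|^2\ge\int_0^1|\partial_1F(t,w)|^2dt-C\eta^2\ge a^2-C\eta^2
\]
for almost every $w$. Let $w\to0$.
\end{proof}

\subsection{Frames and a change of parameters}

We use the following case of the theorem of Bourgain and Brezis on Hodge systems, namely the case of $1$-forms. Here $\curl X=(\partial_iX_j-\partial_jX_i)_{i,j}$.

\begin{theorem}[\textbf{Bourgain--Brezis} \cite{BB}]\label{thm:BB}
Let $N\ge2$ and let $X\colon\R^N\to\R^N$ satisfy $\nabla X\in L^N$. Then there is a vector field $Y$ with $\curl Y=\curl X$ and
\[
\|Y\|_\infty+\|\nabla Y\|_N\le C(N)\|\curl X\|_N .
\]
\end{theorem}

Note that $X-Y$ is then a gradient. (It suffices to know the theorem for $X\in C_c^\infty$; the general case follows by density and weak compactness.)

\begin{lemma}\label{lem:frame}
Let $N\ge2$ and let $P\colon\R^N\to G(n,m)$ be Lipschitz and constant outside a compact set. If $\eta=\|\nabla P\|_N\le\eta_0(N,n)$, there is a Lipschitz map $e\colon\R^N\to\R^{n\times m}$ with
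\[
e^Te=I,\qquad ee^T=P,\qquad \|\nabla e\|_N\le C\eta,\qquad\|e^T\nabla e\|_N\le C\eta^2,
\]
where $C=C(N,n)$.
\end{lemma}

\begin{proof}
We may assume $\eta>0$. Let $\phi_t$ be a standard mollifier. By Poincar\'e's inequality, $\phi_t*P$ stays within $C\eta$ of $G(n,m)$. Its nearest point projection $P_t$ onto $G(n,m)$ is therefore smooth in $(\xi,t)$. With $g=\mathsf M|\nabla P|$ and a dot for $\partial_t$,
\begin{equation}\label{eq:Pt}
|\nabla P_t(\xi)|+|\dot P_t(\xi)|\le C\,|\nabla P|_{B(\xi,t)}\le C\min(\eta/t,\,g(\xi)).
\end{equation}
As $t\to\infty$, $P_t$ converges uniformly to a constant, and $\|\nabla P_t\|_N\le C\|\phi_t\|_N\|\nabla P\|_1\to0$. So for a large $\tau$, projecting a constant frame and orthonormalizing gives a smooth frame $e_\tau$ of $P_\tau$ with $\nabla e_\tau$ bounded and $\|\nabla e_\tau\|_N\le\eta^2$.

For $0<t\le\tau$ solve $\dot e_t=\dot P_te_t$. Since $P_t\dot P_t=\dot P_t(I-P_t)$, the matrix $w=(I-P_t)e_t$ solves $\dot w=-\dot P_tw$, so it vanishes. It follows that $P_t\dot e_t=0$ and $e_t^T\dot e_t=0$. Thus $e_t$ is an orthonormal frame of $P_t$. Put $\omega_i=e_t^T\partial_ie_t$. Differentiating $P_te_t=e_t$ and $e_t^T\dot e_t=0$ gives
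\[
\partial_ie_t=e_t\omega_i+(\partial_iP_t)e_t,\qquad
\dot\omega_i=\dot e_t^T\partial_ie_t-(\partial_ie_t)^T\dot e_t .
\]
The term $e_t\omega_i$ does not contribute to $\dot\omega_i$, so $|\dot\omega_i|\le C|\dot P_t||\nabla P_t|$. By \eqref{eq:Pt},
\[
|\omega_i|\le C|\nabla e_\tau|+C\int_0^\infty\min(\eta/s,g)^2\,ds\le C|\nabla e_\tau|+C\eta g .
\]
The maximal theorem now gives both norm bounds for $e_t$, uniformly in $t$. As $g$ is bounded, the $e_t$ are uniformly Lipschitz and converge uniformly as $t\to0$. Their limit is the required frame.
\end{proof}

The next proposition is the key step. The bounds in its conclusion depend only on the Gauss map, and not on the quality of the given parametrization.

\begin{proposition}\label{prop:reparam}
There are $\delta_0,C>0$, depending only on $n$, with the following property. Let $\Psi\colon\R^m\to\R^n$ satisfy $\|D\Psi^TD\Psi-I\|_\infty+\|D^2\Psi\|_m\le\delta_0$. Suppose that $P_\Psi$ is Lipschitz and constant outside a compact set, and put $\eta=\|\nabla P_\Psi\|_m$. Then there is a bi-Lipschitz homeomorphism $u$ of $\R^m$ such that $\Phi=\Psi\circ u^{-1}$ satisfies
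\[
\|D\Phi^TD\Phi-I\|_\infty\le C\eta^2,\qquad\|D^2\Phi\|_m\le C\eta .
\]
\end{proposition}

\begin{proof}
For $m=1$ take the arclength parametrization; then $|\Phi''|=\|P_\Phi'\|$.

Let $m\ge2$. Since $\eta\le C\delta_0$, Lemma~\ref{lem:frame} gives a frame $e$ of $P_\Psi$. Put $\omega_i=e^T\partial_ie$ and $X=e^TD\Psi$, an $m\times m$ matrix with columns $X_j$. Then $D\Psi=eX$, $X^TX=D\Psi^TD\Psi$ and $\|\nabla X\|_m\le C\delta_0$. The second derivatives of $\Psi$ cancel in
\[
\partial_iX_j-\partial_jX_i=(\partial_ie)^T\partial_j\Psi-(\partial_je)^T\partial_i\Psi=\omega_i^TX_j-\omega_j^TX_i .
\]
So the curl of each row of $X$ has $L^m$ norm at most $C\eta^2$. Theorem~\ref{thm:BB}, applied to each row, gives $u\colon\R^m\to\R^m$ with
\[
Du=X-Y,\qquad\|Y\|_\infty+\|\nabla Y\|_m\le C\eta^2 .
\]
Thus $\|Du^TDu-I\|_\infty+\|D^2u\|_m\le C\delta_0$, and $u$ is $2$-bi-Lipschitz by Lemma~\ref{lem:bilip}. Its image is closed, and open by invariance of domain, so $u$ is onto. Finally,
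\[
(D\Phi)\circ u=eX(Du)^{-1}=e\bigl(I+Y(Du)^{-1}\bigr).
\]
This gives the first bound. The gradient of the right-hand side is at most $C(|\nabla e|+|\nabla Y|+|Y||D^2u|)$, which gives the second.
\end{proof}

\subsection{Whitney partitions}\label{sec:whitney}

Let $E\subset\cB(0,1)\subset\R^N$ be compact, with $0\in E$. A pair $(y,\rho)\in\R^N\times(0,\infty)$ is \emph{admissible} if $\rho\ge\dist(y,E)$. Another admissible pair $(y',\rho')$ is a \emph{neighbour} of it if $|y-y'|\le\rho$ and $\rho/2\le\rho'\le2\rho$. We write $\hat y$ for a point of $E$ nearest to $y$, and put
\[
\rho_k(y)=\max\bigl(2^{-k},\dist(y,E)\bigr),\qquad k\ge0.
\]
Fix $k$. Since $\rho_k$ is $1$-Lipschitz, Whitney's construction (cf.\ \cite[3.1.13]{Fe}) gives balls $B_j=B(y_j,r_j/4)$ of bounded overlap, where $r_j=\rho_k(y_j)$, and a smooth partition of unity $\{\chi_j\}$ on $\R^N$ subordinate to them with $|D^i\chi_j|\le Cr_j^{-i}$ for $i\le2$. The constants depend only on $N$.

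If $y\in B_j$, then $\frac34r_j\le\rho_k(y)\le\frac54r_j$. Hence $(y_j,r_j)$ is a neighbour of $(y,\rho_k(y))$, and of every $(y_{j'},r_{j'})$ with $y\in B_{j'}$. If in addition $|y|\ge3$, then $r_j>1$.

\section{From finite energy to $W^{2,p}$ charts}

In this section we prove that (2) implies (1$'$) and (1). The central statement concerns sets with
\begin{equation}\label{eq:AR}
\mu(B(x,r))\ge A^{-1}r^m\quad(x\in\Sigma,\ r\le\diam\Sigma),\qquad
\mu(B(y,r))\le Ar^m\quad(y\in\R^n,\ r>0).
\end{equation}

\begin{theorem}[\textbf{local parametrization}]\label{thm:local}
Let $m\le p<\infty$, $p>1$, and assume \eqref{eq:AR}. There are $\eps_0,C>0$, depending only on $n,m,p,A$, such that the following holds. If $x_0\in\Sigma$, $R\le\diam\Sigma$, $0<\eps\le\eps_0$ and
\[
R^{1-m/p}\|\KG\|_{L^p(\Sigma\cap B(x_0,2R))}\le\eps,
\]
then there is a $(1+C\eps^2)$-bi-Lipschitz map $\Phi\colon\R^m\to\R^n$ with $\|D^2\Phi\|_m\le C\eps$ whose image is a $W^{2,p}$ submanifold containing $\Sigma\cap\cB(x_0,R)$.
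\end{theorem}

\begin{remark}
The power $\eps^2$ is optimal; compare \cite[Proposition 4.7]{HB}. On the unit sphere one has $\eps\approx R$. A cap of radius $R$ contains $m+2$ points whose edge vectors have Gram determinant at least $cR^{2m+4}$. This determinant is a homogeneous polynomial of degree $m+1$ in the squared distances, and it vanishes for points of $\R^m$. So the distortion is at least $1+cR^2$.
\end{remark}

\subsection{Upper Ahlfors regularity and tangent planes}

\begin{lemma}\label{lem:upper}
If $\KG\in L^m(\mu)$, then $\mu(B(y,r))\le\bigl(C(n)+\int\KG^m\,d\mu\bigr)r^m$ for every ball.
\end{lemma}

\begin{proof}
By scaling let $r=1$. Since $\mu\{\KG>1\}\le\int\KG^m\,d\mu$, it suffices to consider $G=\{\KG\le1\}$. The measure $\mu$ is finite, so by the upper density theorem \cite[2.10.19]{Fe} the sets
\[
G_j=\{x\in G:\ \mu(\cB(x,t))\le C(m)t^m\text{ for all }t\le1/j\}
\]
increase to almost all of $G$. Fix $j$, let $\nu$ be the restriction of $\mu$ to $G_j$, and put $D(t)=\sup_{a\in\R^n}t^{-m}\nu(\cB(a,t))$. Then $D(t)\le2^mC(m)$ for small $t$.

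Let $\gamma=1/(2m+2)$ and $s=t^{1+\gamma}$. By Lemma~\ref{lem:simplex}(b), $G\cap\cB(a,t)$ lies within $h=Ct^{1+2\gamma}$ of an affine $m$-plane $V$. There is $t_0=t_0(m)<1$ such that $h\le s/2$ for $t\le t_0$. For each $x\in G\cap\cB(a,t)$, the set $V\cap\cB(x,s)$ then contains a disc of radius $s-h$. If $\alpha_m$ is the volume of the unit $m$-ball, Fubini's theorem gives
\[
\alpha_m(s-h)^m\nu(\cB(a,t))\le\int_{V\cap\cB(a,t+s)}\nu(\cB(z,s))\,d\Ha^m(z)\le\alpha_m(t+s)^ms^mD(s).
\]
Hence $D(t)\le(1+Ct^\gamma)D(t^{1+\gamma})$ for $t\le t_0$. On iterating, the product of the factors converges. So $D(t_0)\le C$, independently of $j$. Cover the unit ball by balls of radius $t_0$ and let $j\to\infty$.
\end{proof}

\begin{lemma}\label{lem:planes}
Assume \eqref{eq:AR}, and let $x\in\Sigma$. With $C=C(n,A)$:
\begin{enumerate}
\item[\rm(a)] If $r\le\diam\Sigma$ and two affine $m$-planes pass within $h$ of all points of $\Sigma\cap B(x,r)$, then their directions $H,H'$ satisfy $\|P_H-P_{H'}\|\le Ch/r$.
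\item[\rm(b)] If $\KG(x)<\infty$, there is $H(x)\in G(n,m)$ with $\KT(x,H(x))\le C\KG(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $B(x,r)$ within $cr$ of an affine $(m-1)$-plane is covered by $Cc^{1-m}$ balls of radius $2cr$, so its measure is at most $CAcr^m$. For small $c=c(n,A)$ this is less than $\mu(B(x,r))$. Thus, with $x_0=x$, we can choose $x_1,\dots,x_m\in\Sigma\cap B(x,r)$ with $\dist(x_i,\aff\{x_0,\dots,x_{i-1}\})\ge cr$. Let $H_r$ be the span of the vectors $x_i-x$. Each unit vector of $H_r$ is a combination of them with coefficients bounded by $C/r$.

In (a) we have $|Q_H(x_i-x)|\le2h$, so $\|P_H-P_{H_r}\|\le Ch/r$. The same holds for $H'$.

For (b), the simplex with vertices $x,x_1,\dots,x_m,z$ shows that $|Q_{H_r}(z-x)|\le C\KG(x)r^2$ for all $z\in\Sigma\cap\cB(x,r)$. By (a), $\|P_{H_r}-P_{H_{r/2}}\|\le C\KG(x)r$. Along $r=2^{-i}\diam\Sigma$ the planes therefore converge to some $H(x)$, and $\|P_{H_r}-P_{H(x)}\|\le C\KG(x)r$. Given $z\ne x$, use the radius with $r/2<|z-x|\le r$.
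\end{proof}

\subsection{Approximate retractions}

We start the proof of Theorem~\ref{thm:local}. Normalize $x_0=0$, $R=1$, and use Section~\ref{sec:whitney} with $N=n$ and $E=\Sigma\cap\cB(0,1)$. Constants depend only on $n,m,p,A$. Put
\[
\kappa(y)=\sup_{r>0}r^{-m}\int_{B(y,r)\cap B(0,2)}\KG\,d\mu,\qquad\kappa_0=\kappa\cdot1_{B(0,3)} .
\]
For every $2$-bi-Lipschitz map $\Phi\colon\R^m\to\R^n$,
\begin{equation}\label{eq:kappa}
\|\kappa_0\circ\Phi\|_p+\|\kappa_0\circ\Phi\|_m\le C\eps .
\end{equation}
Indeed, the operator $g\mapsto\sup_rr^{-m}\int_{B(\Phi(\cdot),r)}|g|\,d\mu$ is bounded from $L^\infty(\mu)$ to $L^\infty(\R^m)$ by \eqref{eq:AR}. It is of weak type $(1,1)$ by the Vitali covering lemma, since $\Phi^{-1}(B(y,r))$ has measure at most $Cr^m$. Interpolation gives the $L^p$ bound. The $L^m$ bound follows because $\Phi^{-1}(B(0,3))$ has measure at most $C$.

To an admissible pair $(y,\rho)$ attach the ball $B_{y,\rho}=B(\hat y,\rho)$ if $\rho<1$, and $B_{y,\rho}=B(0,1)$ if $\rho\ge1$. Choose a point $x\in\Sigma\cap B_{y,\rho}$ at which $\KG$ does not exceed its $\mu$-mean over this ball, using the same point for all pairs with $\rho\ge1$. Put
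\[
V_{y,\rho}=x+H(x),\qquad P_{y,\rho}=P_{H(x)},
\]
and let $\pi_{y,\rho}$ be the orthogonal projection onto $V_{y,\rho}$. All pairs with $\rho\ge1$ share one plane $V_*$. By H\"older's inequality and $p\ge m$, we have $\KG(x)\le C\eps/\min(\rho,1)$. So Lemma~\ref{lem:planes}(b) gives
\begin{equation}\label{eq:Eclose}
\dist(z,V_{y,\rho})\le C\eps\rho\qquad\text{for }z\in E\cap\cB(y,4\rho).
\end{equation}

If $(y',\rho')$ is a neighbour of $(y,\rho)$, then
\begin{equation}\label{eq:coh}
|\pi_{y',\rho'}(y)-\pi_{y,\rho}(y)|+\rho\,\|P_{y',\rho'}-P_{y,\rho}\|\le C\min\bigl(\eps\rho,\ \kappa(y)\rho^2\bigr).
\end{equation}
This is trivial if $\rho,\rho'\ge1$. Otherwise $\rho<2$, and both attached balls have radius at least $\rho/2$ and lie in $B(y,7\rho)\cap B(0,2)$. At both chosen points, therefore, $\KG\le C\min(\eps/\rho,\kappa(y))$. By Lemma~\ref{lem:planes}(b), both planes pass within $C\min(\eps\rho,\kappa(y)\rho^2)$ of all points of $\Sigma\cap B_{y,\rho}$. Now \eqref{eq:coh} follows from Lemma~\ref{lem:planes}(a).

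With the partition of unity for $\rho_k$, define the smooth map $\sigma_k=\sum_j\chi_j\pi_{y_j,r_j}$ on $\R^n$. Outside $B(0,3)$ it is the projection onto $V_*$. Fix $y$, put $\rho=\rho_k(y)$, and differentiate $\sigma_k-\pi_{y,\rho}=\sum_j\chi_j(\pi_{y_j,r_j}-\pi_{y,\rho})$, with the affine map $\pi_{y,\rho}$ held fixed. By \eqref{eq:coh},
\begin{equation}\label{eq:sigma}
|\sigma_k(y)-\pi_{y,\rho}(y)|\le C\eps\rho,\qquad\|D\sigma_k(y)-P_{y,\rho}\|\le C\eps,\qquad|D^2\sigma_k(y)|\le C\kappa_0(y).
\end{equation}

\subsection{The iteration}

Let $M$ be a smooth properly embedded $m$-dimensional submanifold that agrees with $V_*$ outside a compact set, and let $T(y)$ be the projection onto $T_yM$. Call $M$ \emph{$(k,\delta)$-adapted} if:
\begin{enumerate}
\item[(A1)] $M=\Phi(\R^m)$ for a map with $\|D\Phi^TD\Phi-I\|_\infty+\|D^2\Phi\|_m\le\delta$;
\item[(A2)] $|y-\pi_{y,\rho}(y)|\le\delta\rho$ and $\|T(y)-P_{y,\rho}\|\le\delta$ for $y\in M$ and $\rho=\rho_k(y)$;
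\item[(A3)] $\|\nabla T\|_{L^q(M)}\le\delta$ for $q=m$ and $q=p$;
\item[(A4)] $\dist(x,M)\le2^{-k}$ for all $x\in E$.
\end{enumerate}

\begin{lemma}\label{lem:step}
Let $\eps_0$ be small and $\delta=\sqrt\eps$. If $M$ is $(k,\delta)$-adapted, then $M'=\sigma_{k+1}(M)$ is $(k+1,C\eps)$-adapted, and the first term in {\rm(A1)} can be taken to be at most $C\eps^2$. Neither $\eps_0$ nor $C$ depends on $k$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{k+1}$. For $y\in M$ put $z=\sigma(y)$, $\rho=\rho_{k+1}(y)$, $\pi=\pi_{y,\rho}$ and $P=P_{y,\rho}$.

\emph{Step 1: $M'$ is embedded.} The pair $(y,\rho_k(y))$ is a neighbour of $(y,\rho)$. So (A2) and \eqref{eq:coh} give $|y-\pi(y)|\le C\delta\rho$ and $\|T(y)-P\|\le C\delta$. By \eqref{eq:sigma},
\begin{equation}\label{eq:move}
|z-y|\le C\delta\rho,\qquad|D\sigma(y)v-v|\le C\delta|v|\quad\text{for }v\in T_yM .
\end{equation}
By Lemma~\ref{lem:bilip}, $\Phi$ is $2$-bi-Lipschitz. The map $\Psi=\sigma\circ\Phi$ satisfies $|D^2\Psi|\le C|D^2\Phi|+C\kappa_0\circ\Phi$. With \eqref{eq:kappa} and \eqref{eq:move} we get
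\begin{equation}\label{eq:Psi}
\|D\Psi^TD\Psi-I\|_\infty+\|D^2\Psi\|_m\le C\delta .
\end{equation}
So $\Psi$ is also $2$-bi-Lipschitz, and $\sigma|_M=\Psi\circ\Phi^{-1}$ is a smooth $4$-bi-Lipschitz immersion. Hence $M'$ is smooth and properly embedded, and it agrees with $V_*$ outside a compact set. Let $T'$ be its tangent projection.

\emph{Step 2: {\rm(A2)}.} By \eqref{eq:sigma}, $|z-\pi(z)|\le|z-\pi(y)|\le C\eps\rho$. Also, for $v\in T_yM$,
\[
|(I-P)D\sigma(y)v|\le C\eps|v|\le C\eps|D\sigma(y)v|,
\]
so that $\|T'(z)-P\|\le C\eps$. These bounds do not involve $\delta$. By \eqref{eq:move}, $(y,\rho)$ is a neighbour of $(z,\rho_{k+1}(z))$. Thus \eqref{eq:coh} gives (A2) for $M'$ with constant $C\eps$.

\emph{Step 3: {\rm(A3)}.} On $M$ put $S=T'\circ\sigma$ and $L=D\sigma$. Then $(I-S)LT=0$. Differentiating along a unit tangent vector gives
\[
\dot S\,LT=(I-S)\dot L\,T+(I-S)L\,\dot T .
\]
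At $y$, both $S$ and $L$ are within $C\eps$ of $P$, so $\|(I-S)L\|\le C\eps$. Moreover $L$ maps $T_yM$ almost isometrically onto $T_zM'$. Hence $\|\dot SS\|\le C\kappa_0+C\eps|\nabla T|$. Since $\dot S=\dot SS+(\dot SS)^T$, we obtain
\[
|\nabla T'|(\sigma(y))\le C\kappa_0(y)+C\eps|\nabla T|(y).
\]
By \eqref{eq:kappa} and (A3), $\|\nabla T'\|_{L^q(M')}\le C\eps+C\eps\delta\le C\eps$ for $q=m,p$.

\emph{Step 4: {\rm(A1)}.} The map $P_\Psi=T'\circ\Psi$ is Lipschitz and constant outside a compact set, and $\|\nabla P_\Psi\|_m\le C\eps$ by Step 3. In view of \eqref{eq:Psi}, Proposition~\ref{prop:reparam} applies. It gives a parametrization of $M'$ with the two required bounds.

\emph{Step 5: {\rm(A4)}.} Let $x\in E$, and take $y\in M$ with $|x-y|\le2^{-k}$. Then $\rho_{k+1}(y)\le2^{-k}$, so $|x-\sigma(y)|\le2^{1-k}$ by \eqref{eq:move}. Let $w$ be a point of $M'$ nearest to $x$ and let $r=\rho_{k+1}(w)$. Then $2^{-k-1}\le r\le2^{1-k}$ and $|x-w|\le4r$. By \eqref{eq:Eclose} and Step 2, both $x$ and $w$ are within $C\eps r$ of $V_{w,r}$. Since $T'(w)(x-w)=0$, Step 2 also gives $|P_{w,r}(x-w)|\le C\eps r$. Hence $|x-w|\le C\eps r\le2^{-k-1}$.
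\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Since $\rho_0\ge1$, the plane $M_0=V_*$ is $(0,0)$-adapted; (A4) follows from \eqref{eq:Eclose}. Choose $\eps_0$ so small that $C\eps\le\sqrt\eps$ in Lemma~\ref{lem:step}. By induction we get $(k,C\eps)$-adapted surfaces $M_k=\Phi_k(\R^m)$. By Lemma~\ref{lem:bilip}, the maps $\Phi_k$ are $(1+C\eps^2)$-bi-Lipschitz.

Translate the parameters so that $|\Phi_k(0)|\le2^{-k}$. A subsequence converges locally uniformly to a map $\Phi$ with the same bi-Lipschitz constant, and $E\subset\Phi(\R^m)$ by (A4). Weak compactness gives $\|D^2\Phi\|_m\le C\eps$. (For $m=1$ the $\Phi_k$ are arclength parametrizations, so $\Phi_k''$ is also bounded in $L^p$ by (A3).) This completes the proof if $p=m$.

Let $p>m$. By Rellich's theorem we may assume $D\Phi_k\to D\Phi$ almost everywhere, so (A3) yields $\nabla P_\Phi\in L^p$. In particular $P_\Phi$ has a continuous representative. Fix $\xi_0$ and put $P=P_\Phi(\xi_0)$. Near $\xi_0$ the map $w=P\circ\Phi$ satisfies $|Dw\,v|\ge|v|/2$. By Lemma~\ref{lem:bilip} it is bi-Lipschitz on a small ball, and by invariance of domain it maps this ball onto an open subset of the plane $P$. So $\Phi(\R^m)$ is locally the graph of the Lipschitz map $f=(I-P)\Phi\circ w^{-1}$. The derivative $Df$ is a smooth function of $P_\Phi\circ w^{-1}\in W^{1,p}$. Thus $f\in W^{2,p}$.
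\end{proof}

\subsection{Excluding holes}

\begin{proposition}\label{prop:noholes}
Let $m\le p<\infty$, $p>1$ and $\KG\in L^p(\mu)$. If $\Sigma$ satisfies {\rm(i)}, then {\rm(1$'$)} holds. If $\Sigma$ is $m$-fine, then {\rm(1)} holds.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:simplex}(c) and~\ref{lem:upper} give \eqref{eq:AR}. For each $x_0\in\Sigma$ and each small $\eps$, Theorem~\ref{thm:local} applies once $R$ is small. This proves (1$'$), with $M=\Phi(\R^m)$.

Assume also (ii). We claim that $M\cap B(x_0,R/4)\subset\Sigma$ if $\eps$ is small in terms of $M_\Sigma$. Suppose that $z\in M\cap B(x_0,R/4)$ and $r=\dist(z,\Sigma)>0$, and let $x\in\Sigma$ be nearest to $z$. Then $\Sigma\cap\cB(x,r)\subset M$. By \eqref{eq:affine} with $s=N=m$, the set $M\cap\cB(x,r)$ lies within $C\eps r$ of an $m$-plane $x+H'$. So $\beta(x,r)\le C\eps$.

By (ii), there is $H$ such that every point of $(x+H)\cap\cB(x,r)$ is within $C'\eps r$ of $\Sigma\cap\cB(x,r)$, where $C'$ denotes constants that also depend on $M_\Sigma$. Consequently $\|P_H-P_{H'}\|\le C'\eps$. So $z$ is within $C'\eps r$ of $x+P_H(z-x)$, and therefore within $C'\eps r$ of $\Sigma$. For small $\eps$ this contradicts the definition of $r$.
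\end{proof}

\subsection{Topological manifolds of finite energy are fine}

\begin{proposition}\label{prop:top}
Let $\Sigma$ be a topological $m$-manifold. Suppose either that $\KG\in L^m(\mu)$, or that $\mu(\Sigma)<\infty$ and $\sup_x\beta(x,r)\to0$ as $r\to0$. Then $\Sigma$ is $m$-fine.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:simplex}, in both cases $\mu$ is finite and $\beta(x,r)\to0$ for almost every $x$. Put $\ell=n-m-1$ and $\lambda=1/100$. We use reduced homology with $\mathbb Z_2$ coefficients, and call an $\ell$-cycle in $\R^n\setminus\Sigma$ \emph{essential} if it does not bound there. Let $S(x,r,H)=x+\{v\in H^\perp:|v|=r\}$. For $x\in\Sigma$, call $(x,r)$ \emph{linked} if there is $H\in G(n,m)$ such that
\begin{equation}\label{eq:slab}
\dist(y,x+H)\le\lambda r\quad\text{for all }y\in\Sigma\cap\cB(x,2r)
\end{equation}
and $S(x,r,H)$ is essential.

\emph{Step 1: linked pairs carry measure.} Let $(x,r)$ be linked. For $z\in H$ with $|z|\le r$, the sphere $z+S(x,r,H)$ misses $\Sigma$, so it is essential by homotopy. The flat disc that it bounds must meet $\Sigma$, and by \eqref{eq:slab} it does so within $\lambda r$ of $x+z$. Projecting onto $H$ gives
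\begin{equation}\label{eq:lower}
\mu(B(x,2r))\ge\alpha_mr^m .
\end{equation}
It also follows that any other plane $H'$ satisfying \eqref{eq:slab} has $\|P_H-P_{H'}\|\le2\lambda$. Then $S(x,r,H')$ is homotopic to $S(x,r,H)$ in $\R^n\setminus\Sigma$, so it is essential too.

\emph{Step 2: linking propagates.} There is $r_0>0$ such that, whenever $(x,r)$ is linked and $r\le r_0$, some $y\in\Sigma\cap B(x,2r)$ has $\beta(y,10r)\le\lambda/40$. Under the second hypothesis this is clear. Under the first, \eqref{eq:lower} gives a point $y$ with $r\KG(y)\le C\|\KG\|_{L^m(\Sigma\cap B(x,2r_0))}$. The right-hand side tends to $0$ with $r_0$, uniformly in $x$, and Lemma~\ref{lem:simplex}(b) applies.

Thus $\Sigma\cap\cB(x,8r)$ lies within $\lambda r/4$ of a plane $y+H'$. Let $x'\in\Sigma\cap\cB(x,r)$ and $r/2\le r'\le2r$. Then $H'$ satisfies \eqref{eq:slab} for both $(x,r)$ and $(x',r')$. By Step 1, $S(x,r,H')$ is essential. Linear interpolation of centres and radii deforms it into $S(x',r',H')$ without meeting $\Sigma$. So $(x',r')$ is linked.

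Starting from one linked pair $(x,r)$ with $r\le r_0$, we can now increase the radius to $r_0$, move the centre, and decrease the radius again. Hence all pairs $(x',r')$ with $x'\in\Sigma\cap\cB(x,r_0)$ and $r'\le r_0$ are linked.

\emph{Step 3: linked pairs exist.} Let $B=B(x_0,r_0)$ with $x_0\in\Sigma$ arbitrary. The restriction map in \v Cech cohomology $\check H^m(\Sigma)\to\check H^m(\Sigma\setminus B)$ kills the top class of the component containing $x_0$. By Alexander duality, $\tilde H_\ell(\R^n\setminus\Sigma)\to\tilde H_\ell((\R^n\setminus\Sigma)\cup B)$ is not injective. By the Mayer--Vietoris sequence, $B\setminus\Sigma$ contains an essential cycle. We may take it piecewise affine and in general position. Coning then writes it as $\sum_i\partial\Delta_i$, with finitely many nondegenerate $(n-m)$-simplices $\Delta_i\subset B$.

Let $W_i$ be the direction of $\Delta_i$ and let $\Pi_i$ be the projection onto the $m$-plane $W_i^\perp$. The set
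\[
Z_i=\bigl\{x\in\Sigma:\ r^{-m}\Ha^m\bigl(\Pi_i(\Sigma\cap\cB(x,r))\bigr)\to0\text{ as }r\to0\bigr\}
\]
has a null image under $\Pi_i$. Indeed, consider the points at which the quotient is at most $\eta$ for all $r\le1/j$. By the definition of $\Ha^m$ through coverings, their image has outer measure at most $C\eta(\mu(\Sigma)+1)$. Let $j\to\infty$ and then $\eta\to0$. Furthermore, almost every fibre of $\Pi_i|_\Sigma$ is finite \cite[2.10.25]{Fe}, and the difference set $\Sigma-\partial\Delta_i$ is Lebesgue null in $\R^n$. After a small generic translation of all the simplices, we may therefore assume that each $\partial\Delta_i$ misses $\Sigma$, and that $\Delta_i\cap\Sigma$ consists of finitely many points $x\notin Z_i$, at each of which $\beta(x,r)\to0$.

Some $\partial\Delta_i$ is essential. In $\Delta_i\setminus\Sigma$ it is homologous to a sum of small spheres around the points of $\Delta_i\cap\Sigma$. So for one of these points $x$, all small spheres in $x+W_i$ centred at $x$ are essential. Since $x\notin Z_i$, there are $c>0$ and $s_j\to0$ with $\Ha^m(\Pi_i(\Sigma\cap\cB(x,2s_j)))\ge cs_j^m$. Along a subsequence, $\Sigma\cap\cB(x,2s_j)$ lies within $o(s_j)$ of a fixed plane $x+H$. The measure bound forces $\Pi_i|_H$ to be injective, that is, $H\cap W_i=\{0\}$. Hence the homotopy
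\[
w\mapsto x+s_j\frac{Q_Hw+tP_Hw}{|Q_Hw+tP_Hw|},\qquad w\in W_i,\ |w|=1,\ 0\le t\le1,
\]
stays at distance at least $c's_j$ from $x+H$, and misses $\Sigma$ for large $j$. For $t=0$ it is a homeomorphism onto $S(x,s_j,H)$. So $(x,s_j)$ is linked for large $j$. By Step 2, and since $x_0$ was arbitrary, \emph{every} pair with radius at most $r_0$ is linked.

\emph{Step 4: conclusion.} Condition (i) follows from \eqref{eq:lower}. For (ii), let $r\le\diam\Sigma$, $\beta=\beta(x,r)$ and $s=\min(r,r_0)/2$. If $\beta r\ge\lambda s$, then $\beta$ is bounded below by a constant depending only on $\Sigma$, while $\theta\le2$.

Otherwise, a plane $H$ attaining $\beta(x,r)$ satisfies \eqref{eq:slab} for $(x,s)$, so $S(x,s,H)$ is essential. Let $\beta r<h<s$ and let $z\in H$ with $|z|\le r-h$. Shrinking the sphere to radius $h$ and translating it by $z$ keeps it in $\cB(x,r)\setminus\Sigma$. So $\Sigma\cap\cB(x,r)$ has a point within $h$ of $x+z$. Letting $h\to\beta r$ gives $\theta(x,r)\le3\beta$.
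\end{proof}

\section{From $W^{2,p}$ charts to finite energy}

\subsection{A pointwise Taylor estimate}

The following estimate is classical (cf.\ \cite{Ca}). Note that it does not require $p>m$.

\begin{lemma}\label{lem:taylor}
Let $\max(1,m/2)<p<\infty$ and $F\in W^{2,p}(\R^m,\R^n)$. There is $g\in L^p(\R^m)$ such that, for almost every $\xi$ and all $\zeta$,
\[
|F(\zeta)-F(\xi)-DF(\xi)(\zeta-\xi)|\le g(\xi)|\zeta-\xi|^2 .
\]
\end{lemma}

\begin{proof}
Fix $\max(1,m/2)<s<p$. At a Lebesgue point $\xi$ of $DF$, summing Poincar\'e's inequality over the balls $B(\xi,2^{-i}r)$ gives $|DF(\xi)-(DF)_{B(\xi,r)}|\le Cr\,\mathsf M|D^2F|(\xi)$. Combine this with \eqref{eq:affine} for $r=|\zeta-\xi|$, and take $g=C(\mathsf M|D^2F|^s)^{1/s}$.
\end{proof}

\subsection{Proofs of the characterizations}

\begin{proposition}\label{prop:converse}
If $\max(1,m/2)<p<\infty$, then {\rm(1$'$)} implies {\rm(3)}.
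\end{proposition}

\begin{proof}
Cover $\Sigma$ by finitely many balls $B(a,r)$ such that $\Sigma\cap B(a,2r)\subset\Phi(U)$, where $\Phi$ is $L$-bi-Lipschitz on a ball $U$. After shrinking the patches and cutting off, we may assume $\Phi\in W^{2,p}(\R^m,\R^n)$. For $x=\Phi(\xi)\in\Sigma\cap B(a,r)$ let $H(x)$ be the image of $D\Phi(\xi)$, using the first patch that contains $x$; on a null set $H$ is arbitrary. Points $y$ with $|y-x|\ge r$ contribute at most $2/r$ to $\KT$. For the others use Lemma~\ref{lem:taylor}. This gives $\KT(x,H(x))\le2L^2g(\xi)+2/r$ almost everywhere, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:holes}]
Proposition~\ref{prop:converse} and Lemma~\ref{lem:simplex}(a) give (1)$\Rightarrow$(1$'$)$\Rightarrow$(3)$\Rightarrow$(2). A topological manifold satisfying (2) has finite measure, so $\KG\in L^m(\mu)$, and it is $m$-fine by Proposition~\ref{prop:top}. The remaining implications are Proposition~\ref{prop:noholes}.
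\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}{\rm(a)}]
It remains to prove (2)$\Rightarrow$(1) when $\Sigma$ is locally the graph of a Lipschitz map $f$. Then \eqref{eq:AR} holds, and the plane $H(x)$ of Lemma~\ref{lem:planes}(b) is the tangent plane at almost every $x$. By Lemma~\ref{lem:planes}(a) with $r=|x-y|$,
\[
\|P_{H(x)}-P_{H(y)}\|\le C\bigl(\KG(x)+\KG(y)\bigr)|x-y| .
\]
Hence $|Df(\xi)-Df(\zeta)|\le(g(\xi)+g(\zeta))|\xi-\zeta|$ off a null set, with $g\in L^p$. For $p>1$ this inequality characterizes $W^{1,p}$ on balls, by Haj\l asz's theorem \cite{Ha}. So $f\in W^{2,p}$ locally.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}{\rm(a)}]
Let $\Sigma\cap B(a,2r)$ lie on the graph of $f\in W^{2,m}(\R^m,\R)$, and put $J=\sqrt{1+|Df|^2}$. Since $Df\in L^q_{\rm loc}$ for all $q<\infty$, the area formula $d\mu=J\,d\xi$ holds \cite{MM}. In codimension one, the distance to the tangent plane at $x=(\xi,f(\xi))$ is the vertical distance divided by $J(\xi)$. So Lemma~\ref{lem:taylor} gives $\KT(x,T_x\Sigma)\le2g(\xi)/J(\xi)+2/r$ for almost every $x\in\Sigma\cap B(a,r)$. As $(g/J)^mJ\le g^m$, condition (3) follows. Since $\Sigma$ is a topological manifold, Theorem~\ref{thm:main} gives (1) and (2). For the last assertion, cut off $f$ and complete its graph to a closed hypersurface.
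\end{proof}

\section{Examples}

Fix a smooth closed hypersurface $\Sigma_0\subset\R^{m+1}\subset\R^n$ that meets $B(0,3)$ in the flat disc $\R^m\cap B(0,3)$. If $f\colon\R^m\to\R^{n-m}$ is continuous, supported in the unit ball and bounded by $1$, let $\Sigma_f$ be obtained by replacing that disc with the graph of $f$. A \emph{rescaled copy} of $f$ is a map $\xi\mapsto rf((\xi-a)/r)$. The coordinate vectors are denoted by $\mathbf e_i$. To violate both (2) and (3), it suffices to violate (2).

\subsection{Small exponents: proof of Theorem~\ref{thm:range}(b)}

Let $1<p\le m/2$. Since $W^{2,p}\not\subset L^\infty$, there are $\psi_j\in C_c^\infty(B(0,1))$ with $\psi_j(0)=1$ and $\|D^2\psi_j\|_p\le2^{-j}$. Take disjoint cubes $I_j\subset B(0,1/2)$ and put $\Lambda_j=|I_j|^{-1/p}$. Divide $I_j$ into cubes of side $10s_j$. On the small cube with centre $a$ put $f(\xi)=\Lambda_js_j^2\psi_j((\xi-a)/s_j)$, and let $f=0$ outside $\bigcup I_j$. Then $\int_{I_j}|D^2f|^p=10^{-m}\|D^2\psi_j\|_p^p$. Choose $s_j$ so small that $\Lambda_js_j\le1$ and $\|f\|_{C^1(I_j)}\le2^{-j}$. Thus $f\in C^1\cap W^{2,p}$.

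If $2s_j<|\xi-a|<3s_j$, consider the points of the graph over $\xi,\xi+s_j\mathbf e_1,\dots,\xi+s_j\mathbf e_m$ and $a$. They span a simplex of volume $\Lambda_js_j^{m+2}/(m+1)!$ and diameter at most $5s_j$. So $\KG\ge c\Lambda_j$ over a fixed fraction of $I_j$. Each $I_j$ contributes at least a fixed amount to $\int\KG^p\,d\mu$, which is therefore infinite on $\Sigma_f$.

Now let $p=1$. Take $\psi\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,1/2)$, and a smooth convex function $b_s$ with $b_s(t)=|t|$ for $|t|\ge s$. For $\eta,s\le1$, the function $f=\eta\psi(\xi)b_s(\xi_1)$ has $\|f\|_{C^1}+\|D^2f\|_1\le C\eta$. If $|\xi|<1/8$ and $t=\xi_1>s$, the points over $\xi$, $\xi+t\mathbf e_i$ $(1\le i\le m)$ and $\xi-2t\mathbf e_1$ show that $\KG\ge c\eta/t$ over $\xi$. So the energy tends to infinity as $s\to0$. Put rescaled copies with $\eta=2^{-j}$ into disjoint balls, choosing $s=s_j$ so that each copy contributes at least $1$.

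Both examples are $m$-fine by Proposition~\ref{prop:top}.\qed

\subsection{Singular points: proof of Theorem~\ref{thm:range}(c)}

Here $m\ge2$. Write the points of $\R^{m+1}$ as $(\xi,t)$. Let $\Sigma'=\{|\xi|^2=t^2(1-t^2)\}$. Let $\Sigma''$ be a topological sphere, smooth away from $0$, which near $0$ is the cusp $\{|\xi|=t/\log(1/t),\ t>0\}\cup\{0\}$.

For $x=(\xi,t)\neq0$ close to $0$, either set meets $B(x,c|\xi|)$ in a graph of small slope with second derivatives bounded by $C/|\xi|$. Hence $\KT(x,T_x\Sigma)\le C/|\xi|$. The energy near $0$ is at most $C\int|\xi(t)|^{m-1-p}dt$, which is finite for $p<m$.

The set $\Sigma'$ is not a manifold, since removing $0$ disconnects it. The set $\Sigma''$ has density zero at $0$, so it has no bi-Lipschitz chart there.

Finally, $\Sigma'$ is $m$-fine. Condition (i) is clear. For $r\le c|x|$, the set $\Sigma'\cap B(x,2r)$ is a graph of small slope without holes, so $\theta\le C\beta$. For $c|x|\le r\le\diam\Sigma'$, $\beta$ is bounded below by compactness, because neither $\Sigma'$ nor its tangent cone $\{|\xi|=|t|\}$ contains a flat open piece.\qed

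\subsection{Graphs: proof of Theorem~\ref{thm:graph}(b) and (c)}\label{sec:graphs}

(b) Let $0<\eta\le1\le L$. Take a smooth function $\chi$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, and put $f_1(\xi)=L\xi_1\chi(\tau^{-1}\log|\xi|)$. For $\tau\ge1$ we have $\|D^2f_1\|_m^m\le CL^m\tau^{1-m}$, which is at most $\eta^m$ for large $\tau$. On some ball $B(0,2s)$ we have $f_1=L\xi_1$. Put $f_2(\xi)=\eta s\,\psi(\xi/s)$, where $\psi\in C_c^\infty(B(0,2))$ is fixed and equals $\xi_2^2$ on $B(0,1)$. Then $\|D^2f_2\|_m=C\eta$.

Over $B(0,s)$, the graph of $(f_1,f_2)$ has area at least $\alpha_mLs^m$. It is congruent to an open part of the parabolic cylinder $\{(w,\eta w_2^2/s):|w_2|<s\}$. The points over $w$, $w+t\mathbf e_i$ $(1\le i\le m)$ and $w-t\mathbf e_2$, for small $t$, show that $\KG\ge c\eta/s$ there. So this piece has energy at least $cL\eta^m$.

Both this bound and $\|D^2(f_1,f_2)\|_m$ are invariant under rescaling. Let $f$ be a sum of rescaled copies with $\eta=2^{-j}$ and $L=2^{jm}$, placed in small disjoint balls. Then $f\in W^{2,m}$ and $\int_{\Sigma_f}\KG^m\,d\mu=\infty$. The manifold $\Sigma_f$ has finite area, and $\sup_x\beta(x,r)\to0$ by \eqref{eq:affine}. So it is $m$-fine by Proposition~\ref{prop:top}.

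(c) Let $\mathcal R_t$ be the rotation by the angle $t$ in the plane spanned by $\mathbf e_1$ and $\mathbf e_{m+1}$. Let $\varphi$ be smooth on $(0,\infty)$, equal to $\log\log(1/r)$ for small $r$ and to $0$ for $r\ge1$. Since $r\varphi'$ is bounded, $F(x)=\mathcal R_{\varphi(|x|)}x$ and its inverse $\mathcal R_{-\varphi(|x|)}x$ are Lipschitz. Near $0$ we have $|D^2F(x)|\le C/(|x|\log(1/|x|))$, which is in $L^m$ on $\R^m$. So $F(\Sigma_0)$ is a $W^{2,m}$ submanifold.

For any $H\in G(n,m)$, the space $H^\perp$ contains a unit vector $\nu\in\R^{m+1}$. This vector lies in $\mathcal R_t\R^m$ for some $t$, and hence for all angles in $t+\pi\mathbb Z$. Since $\varphi(r)\to\infty$ as $r\to0$, we get $r\nu\in F(\Sigma_0)$ for arbitrarily small $r>0$. Thus $P_H$ is not injective on any neighbourhood of $0$ in $F(\Sigma_0)$.\qed

\medskip
For $m\ge3$ one may also take $\varphi(r)=\sqrt{\log(1/r)}$ near $0$. The result is still a $W^{2,m}$ submanifold, but now $\theta(0,2^{-k})\approx k^{-1/2}$ is not square summable.

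\section{Summable flatness and integral Menger curvature}

To obtain bi-Lipschitz charts alone, no iteration is needed. We apply Theorem~\ref{thm:BB} once, in an ambient space whose dimension exceeds $q$.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
The hypothesis implies $\sup_x\theta(x,r)\to0$ as $r\to0$. By Reifenberg's topological disc theorem \cite{Re,DT}, such a set is a topological $m$-manifold. By invariance of domain, it suffices to embed a neighbourhood of a given point, say $0\in\Sigma$, into $\R^m$ with small distortion.

Let $\eps>0$ be small. After dilating by a power of $2$ and discarding the first terms, we may assume that the sum in the hypothesis is at most $\eps^q$. Fix an integer $N>\max(n,q)$, regard $\R^n$ as a subspace of $\R^N$, and use Section~\ref{sec:whitney} with $E=\Sigma\cap\cB(0,1)$. Constants depend only on $N$.

To each admissible pair $(y,\rho)$ assign a level $i$ and a point $x\in X_i$ as follows. If $\rho<1$, require $2^{-i}\le\rho<2^{1-i}$ and $|x-\hat y|\le2^{-i}$. If $\rho\ge1$, take $i=0$ and a fixed $x\in X_0\cap\cB(0,1)$. In both cases $|x-y|\le3\rho$. Put $\theta_{y,\rho}=\theta(x,100\cdot2^{-i})\le\eps$, and let $P_{y,\rho}\in G(n,m)$ be a plane attaining this number. For neighbouring pairs,
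\begin{equation}\label{eq:coh2}
\|P_{y,\rho}-P_{y',\rho'}\|\le C(\theta_{y,\rho}+\theta_{y',\rho'}).
\end{equation}
Indeed, we may assume that $\rho\le\rho'$ and $\rho<1$. Then the levels differ by at most one and $|x-x'|\le22\cdot2^{-i}$. Each point of the first affine plane in $B(x,2^{-i})$ is within $C\theta_{y,\rho}2^{-i}$ of a point of $\Sigma$, and that point is within $C\theta_{y',\rho'}2^{-i}$ of the second affine plane.

Fix $k$ and put $\tilde P=\sum_j\chi_jP_{y_j,r_j}$. This map is constant outside $B(0,3)$. By \eqref{eq:coh2},
\[
\|\tilde P(y)-P_{y,\rho_k(y)}\|\le C\eps,\qquad|\nabla\tilde P(y)|\le C\sum_{j:\,y\in B_j}\theta_{y_j,r_j}/r_j .
\]
The balls $B_j$ that meet $B(0,3)$ have $r_j\le4$, and each pair $(i,x)$ is assigned to a bounded number of them. Therefore
\[
\int_{\R^N}|\nabla\tilde P|^N\le C\sum_{i\ge0}\sum_{x\in X_i}\theta(x,100\cdot2^{-i})^N\le C\eps^N .
\]
Let $P$ be the nearest point projection of $\tilde P$ onto $G(n,m)$, and let $e$ be its frame from Lemma~\ref{lem:frame}. Regard the columns of $e$ as vector fields on $\R^N$. Theorem~\ref{thm:BB} gives $u_k\colon\R^N\to\R^m$ with $u_k(0)=0$ and
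\[
\|Du_k-e^T\|_\infty+\|D^2u_k\|_N\le C\eps .
\]

Let $a,b\in E$ with $2^{-k}\le r=|a-b|\le1$, and put $B=B(a,r)\subset\R^N$. By Poincar\'e's inequality, the ball $B(a+\frac34r\mathbf e_N,r/4)\subset B$ contains a point $y$ with $|(Du_k)_B-e(y)^T|\le C\eps$. So \eqref{eq:affine} with $s=N$ gives
\[
\bigl|\,|u_k(b)-u_k(a)|-|P(y)(b-a)|\,\bigr|\le C\eps r .
\]
Since $E\subset\R^n$, we have $r/2\le\rho_k(y)\le r$. Thus $(y,\rho_k(y))$ is a neighbour of $(a,r)$, and $\|P(y)-P_{a,r}\|\le C\eps$. Also $|(I-P_{a,r})(b-a)|\le C\eps r$, because $a,b\in\Sigma$. Hence
\[
\bigl|\,|u_k(b)-u_k(a)|-|b-a|\,\bigr|\le C\eps|b-a| .
\]
The maps $u_k$ are uniformly Lipschitz. A subsequential limit is $(1+C\eps)$-bi-Lipschitz on $\Sigma\cap B(0,1/2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DV}]
In both cases $\Sigma$ satisfies (i), and $\theta(x,r)\le C\beta(x,2r)$ for all $x$ and all small $r$. For compact LLC manifolds, the first fact is the lower volume bound in \cite{Ki}, and the second is \cite[Theorem 1.3]{DV}. So it suffices to show that some power of $\beta(x,r)$ is summable over the pairs with $x\in X_i$ and $r=200\cdot2^{-i}\le\diam\Sigma$.

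Take such a pair with $\beta=\beta(x,r)\in(2^{-j},2^{1-j}]$, $j\ge1$, and choose $x_0=x,x_1,\dots,x_{m+1}$ as in \eqref{eq:greedy}. Let $s=c\beta^{m+1}r$, with $c=c(m)$ small. If $|y_h-x_h|\le s$ for all $h$, the volume of the simplex changes by at most $Csr^m$. Hence
\[
K(y_0,\dots,y_{m+1})\ge c'\beta^{m+1}/r,\qquad\beta r/2\le|y_1-y_0|\le3r .
\]
By (i), the set $\prod_{h<l}(\Sigma\cap B(x_h,s))$ contributes at least $c''\beta^{q_0}$ to $\mathcal E^l_{ml}(\Sigma)$, where $q_0=2ml(m+1)$.

For fixed $j$, a point of $\Sigma^l$ lies in at most $Cj$ of these sets. Indeed, $|y_1-y_0|$ leaves at most $Cj$ choices of $i$, and $y_0$ then leaves at most $C$ choices of $x$. So there are at most $Cj2^{jq_0}\mathcal E^l_{ml}(\Sigma)$ pairs with this value of $j$. It follows that $\sum\beta^{q_0+1}<\infty$, and Theorem~\ref{thm:sum} applies.
\end{proof}

\end{document}
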